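\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[Self-extensions for finite groups of Lie type]{Self-extensions of Simple Modules for Finite Groups of Lie Type}
\author{Claude}
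\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups of Lie type for which some simple module in the defining characteristic $p$ has a non-split extension by itself. Apart from five small groups that are not perfect, they are exactly the symplectic groups over $\FF_p$. This settles a question going back to Humphreys in 1985, with no restriction on the prime, the field or the rank. As an application we show that, outside the groups $\Sp_{2n}(p)$, the Suzuki and Ree groups, and an explicit finite list, only the trivial and Steinberg characters remain irreducible modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group over $k=\overline{\FF}_p$, with Coxeter number $h$. Simple $G$-modules have no self-extensions, and Andersen \cite{And} proved the same for the Frobenius kernels of $G$, unless $p=2$ and $G$ has type $C_n$.

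Now let $F$ be a Steinberg endomorphism of $G$, and let $G^F$ be the corresponding finite group, defined over $\FF_q$. Self-extensions do occur for $\SL_2(p)$. Humphreys \cite{Hum1} constructed them for $\Sp_4(p)$ and suggested that type $C_n$ is exceptional in this respect; see also \cite[Ch.~12]{Hum2}. Examples for $\Sp_{2n}(p)$ with $p$ odd were given by Tiep and Zalesskii \cite{TZ1} and by Pillen \cite{Pil}. In the other direction, Bendel, Nakano and Pillen showed that no other groups have self-extensions if $p\ge 3(h-1)$ \cite{BNP1,BNP2}, or if $q$ is a proper power of $p$ of size at least about $h^2$ \cite{BNP3}. Various groups of small rank have been treated directly, as in \cite{AJL,Sin}. For a given field these results cover only finitely many groups, and as far as we know the general question has remained open. It also arises in the study of adequate representations \cite{GHT}. Our main result answers it.

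Throughout, we identify $A_1$ with $C_1$ and $B_2$ with $C_2$. When $p=2$, types $B_n$ and $C_n$ give isomorphic finite groups, and we always use $C_n$. We write $G^F=\Sp_{2n}(p)$ to mean that $G$ has type $C_n$ and $q=p$.

\begin{thm}\label{MT}
There is a simple $kG^F$-module $L$ with $\Ext^1_{G^F}(L,L)\ne0$ if and only if
\begin{enumerate}
\item\label{MT.Sp} $G^F=\Sp_{2n}(p)$ for some $n\ge1$, or
\item\label{MT.small} $G^F$ is one of $\SU_3(2)$, $G_2(2)$, ${}^2B_2(2)$, ${}^2G_2(3)$, ${}^2F_4(2)$.
\end{enumerate}
In case \eqref{MT.Sp}, suppose that $p$ is odd or $n\ge3$, and let $\alpha_n$ be the long simple root. If $\Ext^1_{G^F}(L(\la),L(\la))\ne 0$ for a restricted weight $\la$, then this space has dimension one and
\[
\tfrac{p-3}{2}\le\langle\la,\alpha_n^\vee\rangle\le\tfrac{p-1}{2}.
\]
\end{thm}

Self-extensions control how a simple module can lift to characteristic zero. Tiep and Zalesskii \cite{TZ1,TZ2} studied the ordinary representations of $G^F$ that remain irreducible modulo $p$. Their method requires $p>3$ and a representation that can be written over an unramified extension of $\QQ_p$. Theorem~\ref{MT} makes the second condition automatic, and restriction to Levi subgroups removes the first.

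\begin{thm}\label{MT2}
Suppose that $G^F$ is not $\Sp_{2n}(p)$ and is not a Suzuki or Ree group. Assume that
\begin{enumerate}
\item $q\ge4$ and $G^F\ne G_2(4),G_2(5)$, or
\item $G$ has rank at least $5$.
\end{enumerate}
Then the trivial and Steinberg characters are the only irreducible complex characters of $G^F$ that remain irreducible modulo $p$.
\end{thm}

The strategy comes from the work of Garibaldi, Guralnick and Nakano on globally irreducible Weyl modules \cite{GGN1,GGN2}. They restrict to a Levi subgroup and pass to the summand containing the highest weight. A rank one computation then leaves only small weights, and the case of a dominant root is decided by the entries of a Cartan matrix. We apply this plan to the weights $\nu$ that label the filtration of $\ind_{G^F}^Gk$, a tool due to Bendel, Nakano and Pillen. The new point is that the Levi subgroup cannot be chosen in advance. We follow an extension from chamber to chamber, and show that it must become visible on the rank one Levi subgroup attached to some wall (Theorem~\ref{thm:wall}). This bounds $\nu$ by the length of a root, independently of $p$ and of the rank. Comparing weights for several positive systems is already a feature of Andersen's argument in \cite{And}.

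Two things are not done here. For $\Sp_{2n}(p)$ we do not decide which of the weights allowed by Theorem~\ref{MT} actually carry a self-extension. We also do not classify the irreducible reductions for the groups excluded from Theorem~\ref{MT2}. Some exclusions are needed there, as the Weil characters of $\Sp_{2n}(p)$ and the characters of degree $3$ of $\SL_3(2)$ show.

\section{Definitions and notation}

\subsection{Roots and weights:}
Fix an $F$-stable maximal torus $T$ inside an $F$-stable Borel subgroup. Let $X$ be the weight lattice, $X^+$ the set of dominant weights, $\Phi\supset\Phi^+\supset\Pi$ the roots, positive roots and simple roots, and $W$ the Weyl group, with longest element $w_0$. Simple roots $\alpha_i$ and fundamental weights $\omega_i$ are numbered as in Bourbaki, and $\rho=\sum\omega_i$. In type $C_n$ we have $\omega_1=\ep_1$ and $\alpha_n=2\ep_n$, and $V$ denotes the natural module.

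Let $|\cdot|$ be the $W$-invariant Euclidean norm on $X\otimes\RR$ for which long roots have squared length $2$. For $w\in W$, write $\mu\le_w\nu$ if $\nu-\mu$ is a sum of elements of $w\Phi^+$; we omit $w$ when $w=1$. The divided powers of the root vector $e_\alpha$ are denoted $e_\alpha^{(j)}$.

\subsection{Finite groups and kernels:}\label{S:kernel}
The facts about $F$ that we use are in \cite[\S\S10--13]{St2}. The map $F^*\colon\mu\mapsto\mu\circ F$ on $X\otimes\RR$ is $q$ times an isometry, and we take this as the definition of $q$. There are a permutation $\alpha\mapsto\alpha'$ of $\Phi$ and powers $q_\alpha$ of $p$, depending only on the length of $\alpha$, such that
\[
F^*\alpha'=q_\alpha\alpha,\qquad\text{and hence}\qquad q_\alpha|\alpha|=q|\alpha'|.
\]
For the Suzuki and Ree groups, $q^2$ is an odd power of $p$ and $\alpha\mapsto\alpha'$ interchanges the two root lengths. In all other cases $q_\alpha=q$. Note that $q\ge p$ except for ${}^2B_2(2)$, ${}^2G_2(3)$ and ${}^2F_4(2)$.

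The simple $kG^F$-modules are the restrictions of the simple $G$-modules $L(\la)$ with $0\le\langle\la,\alpha^\vee\rangle<q_\alpha$ for all $\alpha\in\Pi$. We fix such a weight $\la$ and put $L=L(\la)$.

Let $K$ be the scheme-theoretic kernel of $F$, so that $F$ identifies $G/K$ with $G$. For $w\in W$, let $K_w$ be the intersection of $K$ with the maximal unipotent subgroup whose roots are $w\Phi^+$. Its distribution algebra has a basis of ordered monomials in the $e_\beta^{(j)}$ with $\beta\in w\Phi^+$ and $j<q_\beta$, and $K=K_{ww_0}(K\cap T)K_w$. The module $L$ remains simple over $K$. See \cite[II.3]{Jan} for these facts, and \cite[\S2]{BNP+} for the Suzuki and Ree groups. A nonzero $K_w$-fixed weight vector generates $L$, so its weight is the highest one for $\le_w$. Therefore
\begin{equation}\label{eq:line}
L^{K_w}=L_{w\la}.
\end{equation}

\subsection{Induced and Weyl modules:}
Write $\nabla(\nu)$ and $\Delta(\nu)$ for the induced and Weyl modules of highest weight $\nu$, and $Y^F$ for the pullback of a $G$-module $Y$ along $F$. Put
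\[
\cG=\ind_{G^F}^Gk\qquad\text{and}\qquad h^i(Y)=\Ext^i_G(L,L\otimes Y).
\]
Since $G/G^F$ is affine, $\Ext^i_{G^F}(L,L)\cong h^i(\cG)$. The Lang map identifies $G/G^F$ with $G$, on which $x\in G$ acts by $y\mapsto xyF(x)^{-1}$. The good filtration of $k[G]$ \cite[II.4.20]{Jan} therefore gives an exhaustive ascending filtration of $\cG$ with factors
\[
\cG_\nu=\nabla(\nu)\otimes(\Delta(\nu)^*)^F\qquad(\nu\in X^+).
\]
Each occurs once, and they can be taken in any order compatible with $\le$; compare \cite[\S3]{BNP+}. As $h^1(\cG_0)=\Ext^1_G(L,L)=0$, we obtain
\begin{equation}\label{eq:sum}
\dim\Ext^1_{G^F}(L,L)\le\sum_{\nu\ne0}\dim h^1(\cG_\nu).
\end{equation}

\subsection{Lifts:}
Let $\WW$ be the ring of Witt vectors of $k$, and let $H$ be a finite group. We call a $kH$-module \emph{liftable} if it is the reduction of a matrix representation of $H$ over $\WW/p^2\WW$.

\begin{lem}\label{lem:lift}
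\begin{enumerate}
\item\label{lift.sum} A direct summand of a liftable module is liftable.
\item\label{lift.rigid} Let $S$ be a simple $kH$-module with $\Ext^1_H(S,S)=0$. Then at most one ordinary character reduces to $S$, and if one does, then $S$ is liftable.
\end{enumerate}
\end{lem}

\begin{proof}
A lift of a direct sum has the block form $\left(\begin{smallmatrix}A&pB\\ pC&D\end{smallmatrix}\right)$, and $A$ is multiplicative modulo $p^2$. This gives \eqref{lift.sum}.

In \eqref{lift.rigid}, the universal deformation ring of $S$ \cite{Maz,dSL} has tangent space $\Ext^1_H(S,S)=0$, so it is a quotient of $\WW$. It thus has at most one $\WW$-algebra homomorphism to the valuation ring of any finite extension of $\WW[1/p]$. If it has one, it equals $\WW$.
\end{proof}

\section{Example: simple modules of $\SL_2$}\label{S:sl2}

Identify the dominant weights of $\SL_2$ with the nonnegative integers, and write $a=\sum a_ip^i$ for the expansion in base $p$. The module $L(a)$ is the tensor product of the Frobenius twists $L(a_i)^{(i)}$. If $v$ is a highest weight vector, it follows that
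\begin{equation}\label{eq:digits}
e_{-\alpha}^{(j)}v\ne0\quad\Longleftrightarrow\quad j_i\le a_i\ \text{ for all } i.
\end{equation}

The next result is needed only for Theorem~\ref{MT2}. For $Q=p$ it is the restriction on Jordan blocks that underlies \cite{TZ1}.

\begin{prop}\label{prop:sl2}
Let $Q=p^r$ and $0\le a<Q$. If $L(a)$ is liftable as a module for $\SL_2(Q)$, then one of the following holds:
\begin{enumerate}
\item $a=0$ or $a=Q-1$.
\item $Q=p$ and $a=p-2$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $Q>2$. Let $U=\{u(t):t\in\FF_Q\}$ be the upper unitriangular group, and let $[t]\in\WW$ be the Teichm\"uller lift of $t$. As in \cite{Ray}, put
\[
x_i=-\sum_{t\ne0}[t]^{-p^i}u(t)\in\WW U\qquad(i\in\ZZ/r\ZZ).
\]
The trivial character of $U$ kills $x_i$. Fix a nontrivial additive character $\psi$ of $\FF_Q$. For $c\ne0$, the character $u(t)\mapsto\psi(ct)$ sends $x_i$ to $[c]^{p^i}g_i$, where $g_i$ is a Gauss sum. By Stickelberger's theorem, $g_i^{p-1}/p$ is a unit. Hence $x_i^p=(g_i^p/g_{i+1})x_{i+1}$, and comparing coefficients shows that
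\[
x_i^p=p\,c_i\,x_{i+1}\qquad\text{with }c_i\in\WW^\times.
\]
On $L(a)$ we have $u(t)=\sum_{j\le a}t^je_\alpha^{(j)}$. So for $0\le i<r$ the element $x_i$ acts as $e_\alpha^{(p^i)}$, that is, as a single nilpotent Jordan block of size $a_i+1$ on the $i$th tensor factor.

Suppose that $L(a)$ lifts. Using a Jordan basis, write the action of $x_i$ on the lift as $\tilde x+pY$ with $\tilde x^p=0$. Taking $p$th powers gives the following identity on $L(a)$:
\begin{equation}\label{eq:trace}
c_i\,x_{i+1}=\sum_{j=0}^{p-1}x_i^{\,j}\,Y\,x_i^{\,p-1-j}.
\end{equation}
If $r=1$ and $1\le a\le p-3$, apply \eqref{eq:trace} to a vector $z$ with $x_0z\ne0=x_0^2z$. The right side vanishes because $x_0^{p-2}=0$, which is a contradiction.

If $r\ge2$ and $a_i\le p-2$, then $x_i^{p-1}=0$. So \eqref{eq:trace} shows that $x_{i+1}$ kills the kernel of $x_i$, and this forces $a_{i+1}=0$. Going around $\ZZ/r\ZZ$, we find that the digits of $a$ are all $p-1$ or all $0$.
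\end{proof}

\section{Levi subgroups}

\subsection{Restriction to Levi subgroups:}\label{S:levi}
For $J\subseteq\Pi$, let $G_J$ be the derived group of the standard Levi subgroup; we write $G_\alpha\cong\SL_2$ when $J=\{\alpha\}$. The sum of the weight spaces of $L$ over any coset of $\ZZ J$ is a direct summand of $L$ as a $G_J$-module. For the coset of $\la$, this summand is the simple $G_J$-module of highest weight $\la$. This is Smith's theorem \cite{Smi}, \cite[II.2.11]{Jan}, and it is the decomposition that drives \cite[\S4]{GGN2}.

\begin{lem}\label{lem:levi}
Suppose that $G^F$ is not a Suzuki or Ree group and that $L$ is liftable as a $G^F$-module.
\begin{enumerate}
\item\label{levi.one} For $\alpha\in\Pi$, every $G_\alpha$-summand of $L$ is liftable as a module for $\SL_2(q)$.
\item\label{levi.two} Let $G$ have rank at least $5$, and let $\alpha,\delta\in\Pi$ be the end nodes of a subdiagram $I$ of type $A_l$ with $l\ge3$. If $L(a)\boxtimes L(b)$ is a summand of $L$ for $G_\alpha\times G_\delta$, with $a,b<q$, then $a=b\in\{0,q-1\}$.
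\end{enumerate}
\end{lem}

\begin{proof}
For $w\in W$, let $F_w$ be $F$ followed by conjugation by a representative of $w$. By Lang's theorem $G^{F_w}$ is conjugate to $G^F$ in $G$, so $L$ is liftable for $G^{F_w}$. For \eqref{levi.one}, choose $w$ with $w\alpha'=\alpha$. Then $F_w$ stabilizes $G_\alpha$, with fixed points conjugate to $\SL_2(q)$, and Lemma~\ref{lem:lift}\eqref{lift.sum} applies.

For \eqref{levi.two}, there is $u\in W$ with $u\alpha'=\pm\alpha$ and $u\delta'=\pm\delta$. Indeed, take $u=1$ in the split case and $u=w_0$ for ${}^2A_n$ and ${}^2E_6$. For ${}^2D_n$, choose $u$ so that $\beta\mapsto u\beta'$ changes the sign of one coordinate not involved in $\alpha$ or $\delta$; this is possible since $n\ge5$. The longest element $w_I$ of the Weyl group of $I$ sends $\alpha$ to $-\delta$ and $\delta$ to $-\alpha$. Thus for $w=w_Iu$ the map $F_w$ interchanges $G_\alpha$ and $G_\delta$. Its fixed points in the product form a group $\SL_2(q^2)$, on which $L(a)\boxtimes L(b)$ becomes $L(a+qb)$. Now apply Proposition~\ref{prop:sl2}.
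\end{proof}

\subsection{Crossing a wall:}\label{S:wall}
In the rest of this section $F$ is arbitrary and $N$ is a finite-dimensional $G$-module. The first lemma is standard.

\begin{lem}\label{lem:fixed}
For $w\in W$, the projection $(L\otimes N)^{K_w}\to L_{w\la}\otimes N$ is injective. In particular, each weight of $(L\otimes N)^{K_w}$ is $w\la+\mu$ for some weight $\mu$ of $N$.
\end{lem}

\begin{proof}
A nonzero fixed vector is a nonzero $K_w$-homomorphism $N^*\to L$. Since $K_w$ is unipotent, the image contains a nonzero fixed vector. By \eqref{eq:line} it contains $L_{w\la}$.
\end{proof}

Let $\gamma$ be a weight of $\Ext^1_K(L,L\otimes N)$. It is a character of $KT/K$, and its weight space is $\Ext^1_{KT}(L\otimes\gamma,L\otimes N)$. Take a non-split sequence of $KT$-modules
\[
0\to L\otimes N\to E\to L\otimes\gamma\to0.
\]
Suppose that $f$ is a linear form on $X\otimes\RR$, vanishing on no root, such that
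\begin{equation}\label{eq:f}
f(\gamma)>f(\mu)\quad\text{for all weights $\mu$ of $N$}.
\end{equation}
Let $y\in W$ be the element for which $f$ is positive on $y\Phi^+$. Among the weights of $E$, the form $f$ attains its maximum only at $y\la+\gamma$, and this weight has multiplicity one. Let $E'$ be the $KT$-submodule generated by that weight space. It has a unique maximal submodule $R$, and it maps onto the simple module $L\otimes\gamma$. Hence
\[
R=E'\cap(L\otimes N),
\]
and $R\ne0$ because the sequence does not split.

Call $w\in W$ \emph{good} if $E'\setminus R$ contains a $K_w$-fixed vector $v$ of weight $w\la+\gamma$. Such a vector generates $E'$, so all weights of $E'$ are then $\le_w w\la+\gamma$. The element $y$ is good.

\begin{lem}\label{lem:good}
Let $w$ be good, with vector $v$ as above.
\begin{enumerate}
\item\label{good.wt} Some weight $\mu$ of $N$ satisfies $\mu\le_w\gamma$.
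\item\label{good.wall} Let $\alpha\in\Pi$, and suppose that $ws_\alpha$ is not good. Put $\beta=w\alpha$ and $a=\langle\la,\alpha^\vee\rangle$. Then there is an index $i$ with $p^i<q_\alpha$ and $a_i\le p-2$ such that, for $d=(a_i+1)p^i$, the vector $e_{-\beta}^{(d)}v$ is a nonzero $K_w$-fixed element of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $R$ has a nonzero $K_w$-fixed weight vector. Its weight is $w\la+\mu$ as in Lemma~\ref{lem:fixed}, and is $\le_ww\la+\gamma$. This proves \eqref{good.wt}.

For \eqref{good.wall}, put $v_j=e_{-\beta}^{(j)}v$ for $0\le j<q_\alpha$. The root $\beta$ is simple in $w\Phi^+$. Hence the $v_j$ span the sum of the weight spaces of $E'$ over $w\la+\gamma+\ZZ\beta$. For weight reasons they are killed by all $e_\delta^{(l)}$ with $\delta\in w\Phi^+\setminus\{\beta\}$ and $0<l<q_\delta$. By Smith's theorem and \eqref{eq:digits}, we have $v_j\in R$ if and only if $j_i>a_i$ for some $i$.

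Suppose that every $v_j$ lying in $R$ is zero. Then $v_j=0$ for $j>a$, so $v_a$ is also killed by the divided powers of $e_{-\beta}$. It is therefore fixed by $K_{ws_\alpha}$. It has weight $ws_\alpha\la+\gamma$ and is not in $R$. So $ws_\alpha$ is good, contrary to assumption.

Let $d$ be minimal with $0\ne v_d\in R$. By minimality $v_d$ is killed by the divided powers of $e_\beta$, so it is fixed by $K_w$. Choose $i$ with $d_i>a_i$, and put $d'=(a_i+1)p^i$. Then $p^i<q_\alpha$, $a_i\le p-2$, $d'\le d$ and $v_{d'}\in R$. By Lucas's theorem,
\[
e_{-\beta}^{(d-d')}v_{d'}=\binom{d}{d'}v_d=\binom{d_i}{a_i+1}v_d\ne0.
\]
Thus $v_{d'}\ne0$, and so $d=d'$.
\end{proof}

\begin{thm}\label{thm:wall}
Let $\gamma$ be a weight of $\Ext^1_K(L,L\otimes N)$ that lies outside the convex hull of the weights of $N$. Then there are $w\in W$, $\alpha\in\Pi$ and $i\ge0$ for which the following hold, where $\beta=w\alpha$, $a=\langle\la,\alpha^\vee\rangle$ and $d=(a_i+1)p^i$.
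\begin{enumerate}
\item\label{wall.d} $p^i<q_\alpha$ and $a_i\le p-2$. In particular, $d\le(1-1/p)q_\beta$.
\item\label{wall.m} $L\otimes N$ contains a nonzero $K_w$-fixed vector $m$ of weight $w\la+\gamma-d\beta$. In particular, $\gamma-d\beta$ is a weight of $N$.
\item\label{wall.kill} If $d=p-1$, then $e_{-\beta}m=0$.
\end{enumerate}
\end{thm}

\begin{proof}
The hypothesis allows us to choose $f$ as in \eqref{eq:f}. The element $yw_0$ is not good, since otherwise Lemma~\ref{lem:good}\eqref{good.wt} would give a weight $\mu$ of $N$ with $f(\mu)\ge f(\gamma)$. Along a gallery from $y$ to $yw_0$ we therefore find a good $w$ such that $ws_\alpha$ is not good. Take $m=e_{-\beta}^{(d)}v$ as in Lemma~\ref{lem:good}\eqref{good.wall}. The last assertion of \eqref{wall.m} follows from Lemma~\ref{lem:fixed}, and \eqref{wall.kill} holds because $e_{-\beta}e_{-\beta}^{(p-1)}=0$.
\end{proof}

\section{Analysis of $h^1(\cG_\nu)$}

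\subsection{}
We first pass from $G$ to $K$.

\begin{lem}\label{lem:LHS}
Let $0\ne\nu\in X^+$. Then $h^0(\cG_\nu)=0$, and $\dim h^1(\cG_\nu)$ is at most the multiplicity of the weight $F^*\nu$ in $\Ext^1_K(L,L\otimes\nabla(\nu))$.
\end{lem}

\begin{proof}
Define $G$-modules $Y_j$ by $Y_j^F=\Ext^j_K(L,L\otimes\nabla(\nu))$. The Lyndon--Hochschild--Serre spectral sequence gives $h^0(\cG_\nu)=\Hom_G(\Delta(\nu),Y_0)$ and an exact sequence
\[
0\to\Ext^1_G(\Delta(\nu),Y_0)\to h^1(\cG_\nu)\to\Hom_G(\Delta(\nu),Y_1).
\]
Let $\xi$ be a weight of $Y_0$. A nonzero $K$-homomorphism of weight $F^*\xi$ sends a highest weight vector of $L$ to a nonzero fixed vector of weight $\la+F^*\xi$. By Lemma~\ref{lem:fixed}, $F^*\xi$ is a weight of $\nabla(\nu)$. So $|\xi|\le|\nu|/q<|\nu|$, and no dominant weight $\xi$ of $Y_0$ satisfies $\xi\ge\nu$. It follows that $\Hom_G(\Delta(\nu),Y_0)$ and $\Ext^1_G(\Delta(\nu),Y_0)$ vanish. Finally, $\Delta(\nu)$ is generated by one vector of weight $\nu$, so $\Hom_G(\Delta(\nu),Y_1)$ embeds in $(Y_1)_\nu$.
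\end{proof}

\subsection{}
We can now show that at most one term survives in \eqref{eq:sum}.

\begin{thm}\label{thm:nu}
Suppose that $G^F$ is not $\SL_2(2)$, $\Sp_4(2)$, or one of the groups in Theorem~\ref{MT}\eqref{MT.small}. If $h^1(\cG_\nu)\ne0$, then $G^F=\Sp_{2n}(p)$ and one of the following holds:
\begin{enumerate}
\item\label{nu.odd} $p$ is odd, $\nu=\omega_1$, and $\langle\la,\alpha_n^\vee\rangle\in\{\frac{p-3}2,\frac{p-1}2\}$.
\item\label{nu.two} $p=2$, $\nu=2\omega_1$, and $\langle\la,\alpha_n^\vee\rangle=0$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $\nu\ne0$ and $q\ge p$. The weights of $\nabla(\nu)$ have norm at most $|\nu|$, whereas $|F^*\nu|=q|\nu|$. By Lemma~\ref{lem:LHS}, Theorem~\ref{thm:wall} applies with $N=\nabla(\nu)$ and $\gamma=F^*\nu$. In its notation,
\begin{equation}\label{eq:main}
F^*\nu=\mu+d\beta\qquad\text{for some weight $\mu$ of $\nabla(\nu)$}.
\end{equation}
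Hence
\begin{equation}\label{eq:norm}
(q-1)|\nu|\le q|\nu|-|\mu|\le d|\beta|\le(1-1/p)\,q\,|\beta'|\le(q-1)|\beta'|,
\end{equation}
and so $|\nu|\le|\beta'|$.

\smallskip
\emph{Case 1: $|\nu|=|\beta'|$.} Equality holds throughout \eqref{eq:norm}. Thus $q=p$, so that $|\beta|=|\beta'|$, and $d=p-1$, so that $a=p-2$. Moreover $|\mu|=|\nu|$ and $\mu$ is a positive multiple of $\beta$. Therefore $\mu=\beta$, and $\nu$ is the dominant root in $W\beta$.

For each root $\delta\in W\beta$, let $z_\delta$ span the extremal weight space $\nabla(\nu)_\delta$, and let $v$ span $L_{w\la}$. Let $\pi$ be the projection of $L$ onto the sum of its weight spaces over $w\la+\ZZ\beta$. It commutes with $e_{-\beta}$. The vector $m$ of Theorem~\ref{thm:wall} has weight $w\la+\beta$, and $j\beta$ is not a weight of $\nabla(\nu)$ for $j\ge2$. So $(\pi\otimes1)m$ is a multiple of $v\otimes z_\beta$, and it is nonzero by Lemma~\ref{lem:fixed}. Now Theorem~\ref{thm:wall}\eqref{wall.kill} gives
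\[
e_{-\beta}v=0\qquad\text{and}\qquad e_{-\beta}z_\beta=0.
\]
The first equation says that $p$ divides $a=p-2$. Hence $q=p=2$ and $a=0$.

By conjugation, the second equation gives $e_{-\delta}z_\delta=0$ for all $\delta\in W\beta$. Suppose that $W\beta$ contains adjacent simple roots $\delta$ and $\eta$. Since $\langle\delta,\eta^\vee\rangle=-1$ and $\langle\delta+\eta,\delta^\vee\rangle=1$, the vector $e_{-\delta}e_\eta z_\delta$ is a nonzero multiple of $z_\eta$. But $e_\eta$ commutes with $e_{-\delta}$, so this vector is zero, a contradiction. (For short roots, this is the off-diagonal entry of the matrix $D$ in \cite[\S5]{GGN2}.) So $W\beta$ contains only one simple root. As $\SL_2(2)$, $\Sp_4(2)$ and $G_2(2)$ are excluded, and we do not use type $B_n$ when $p=2$, it follows that $G$ has type $C_n$ and $\beta$ is long. This is \eqref{nu.two}.

\smallskip
\emph{Case 2: $|\nu|<|\beta'|$.} Then $c=\langle\nu,(\beta')^\vee\rangle$ lies in $\{0,\pm1\}$. The weight $\zeta=2\nu-c\beta'$ is orthogonal to $\beta'$, so $F^*\zeta$ is orthogonal to $\beta$. By \eqref{eq:main},
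\[
2\mu=F^*\zeta+b\beta,\qquad\text{where } b=cq_\beta-2d.
\]
The inequality $|2\mu|^2\le|2\nu|^2=|\zeta|^2+c^2|\beta'|^2$ becomes
\begin{equation}\label{eq:zeta}
(q^2-1)|\zeta|^2+b^2|\beta|^2\le c^2|\beta'|^2.
\end{equation}
If $c=0$, this gives $2\nu=\zeta=0$. So $c=\pm1$.

We claim that $\zeta=0$. The long roots span $X\otimes\RR$, so every nonzero weight pairs nontrivially with the coroot of some long root, and has squared norm at least $1/2$. If $\zeta\ne0$, then \eqref{eq:zeta} forces $q=2$, $|\beta'|^2=2$ and $|\zeta|^2\le2/3$. Consequently
\[
1/2<|\nu|^2\le2/3.
\]
In type $C_n$ all squared norms of weights lie in $\frac12\ZZ$. The least squared norm of a nonzero weight is $n/(n+1)$ in type $A_n$, is $2/3$ in type $G_2$, and is at least $3/4$ in the remaining types. So $G$ has type $A_2$ or $G_2$, and our hypothesis leaves only $G^F=\SL_3(2)$. In that case \eqref{eq:main} reads $\nu=(\mu-\nu)+d\beta$. This puts $\nu$ in the root lattice of $A_2$, contradicting $0<|\nu|^2\le2/3$. The claim follows.

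Thus $\beta'=\pm2\nu\in2X$. This happens only for the long roots in type $C_n$, so $\nu=\omega_1$ and $\nabla(\nu)=V$. As $\mu=b\beta/2$ is a weight of $V$, the root $\beta$ is long and $b=\pm1$. Since $\beta$ and $\beta'$ are both long, $G^F$ is not a Suzuki group, $q_\beta=q$ and $\alpha=\alpha_n$. From $cq-2d=\pm1$ we see that $q$ is odd and that $d=(q\pm1)/2$ is prime to $p$. Hence $i=0$ and $q\le2d+1\le2p-1$. So $q=p$ and $a=d-1$, which is \eqref{nu.odd}.
\end{proof}

\section{Verification of the Main Theorems}

\subsection{The symplectic case}
Let $G^F=\Sp_{2n}(p)$. Recall that $\nabla(t\omega_1)=S^tV$ \cite[II.2.17]{Jan}.

\begin{prop}\label{prop:dim}
If $\nu$ and $\la$ are as in Theorem~\ref{thm:nu}\eqref{nu.odd} or \eqref{nu.two}, then $\dim h^1(\cG_\nu)\le1$.
\end{prop}

\begin{proof}
Write $\nu=t\omega_1$ and $N=S^tV$. The weight $\gamma=pt\ep_n$ is conjugate to $F^*\nu$ under $W$, and $\Ext^1_K(L,L\otimes N)$ is a $G$-module. By Lemma~\ref{lem:LHS} it suffices to bound the dimension of $\Ext^1_{KT}(L\otimes\gamma,L\otimes N)$.

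Let $f_0$ be the sum of the coordinates. It is nonnegative on $\Phi^+$, and $|f_0(\mu)|\le t<f_0(\gamma)$ for every weight $\mu$ of $N$. So $\la+\gamma$ is not a weight of $L\otimes N$. In any extension $E$, a fixed highest weight vector of $L\otimes\gamma$ therefore has a unique lift $v_E$ of the same weight. With $d=\langle\la,\alpha_n^\vee\rangle+1\le p-1$, we obtain a linear map
\[
\theta\colon\Ext^1_{KT}(L\otimes\gamma,L\otimes N)\to L\otimes N,\qquad E\mapsto e_{-\alpha_n}^{(d)}v_E.
\]

Suppose that $E$ does not split. In \S\ref{S:wall}, take $f$ close to $f_0$ and positive on $\Phi^+$. Then $1\in W$ is good, with vector $v_E$. The reflection $s=s_{\alpha_n}$ is not good, because $\mu\le_s\gamma$ would give $-t\le f_0(s\mu)\le f_0(s\gamma)=-pt$. By Lemma~\ref{lem:good}\eqref{good.wall}, $\theta(E)$ is nonzero and is fixed by $K_w$ for $w=1$. Thus $\theta$ is injective, and Lemma~\ref{lem:fixed} embeds its image in $N_{\gamma-d\alpha_n}$. This weight space has dimension one, since $\gamma-d\alpha_n=\pm t\ep_n$.
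\end{proof}

It remains to produce self-extensions in characteristic two.

\begin{prop}\label{prop:two}
Let $p=2$, $n\ge3$ and $\la=\omega_1+\dots+\omega_{n-1}$. Then $\Ext^1_{\Sp_{2n}(2)}(L,L)\ne0$.
\end{prop}

\begin{proof}
Put $\tilde G=\Spin_{2n+1}$. There are special isogenies $\sigma\colon G\to\tilde G$ and $\tau\colon\tilde G\to G$ with $\tau\sigma=F$; see \cite{DS}. We denote pullbacks along them by superscripts.

\smallskip
\emph{Step 1.} The map $\tau$ is the quotient by the central subgroup $\mu_2$, followed by the isogeny $\SO_{2n+1}\to G$. The kernel $A$ of the latter is a product of $2n$ copies of the first Frobenius kernel of $\mathbb G_a$, one for each short root. Since $p=2$, the ring $H^\bullet(A,k)$ is the symmetric algebra on $H^1(A,k)$ \cite[I.4.27]{Jan}, and the weights show that $H^1(A,k)\cong V$ as a $G$-module. Let $Y$ be a $G$-module with a good filtration. By \cite[II.4.13]{Jan}, the spectral sequence for $A$ collapses and gives
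\begin{equation}\label{eq:spin}
\dim H^j(\tilde G,Y^\tau)=\dim(S^jV\otimes Y)^G=(Y:\nabla(j\omega_1)).
\end{equation}

\smallskip
\emph{Step 2.} Let $S=\ker\sigma\subset K$. Its Lie algebra contains the short root vectors. By \cite[Thm.~11.1]{St1}, the Steinberg module $L(\rho)$ is $L\otimes L(\omega_n)$, where $L(\omega_n)$ is the pullback along $\sigma$ of the spin module. The Steinberg module is injective over $K$, and hence over $S$. So $L$ is injective over $S$, and $\dim L=2^{n(n-1)}$.

Comparing highest weights and dimensions, we see that $L$ restricts to the Steinberg module of the subgroup of type $D_n$ generated by the short root subgroups. Hence $L$ is simple over $S$, and $L_\la$ is the common kernel of the positive short root vectors.

For a $G$-module $Y$, regard $C(Y)=\Hom_S(L,L\otimes Y)$ as a module for $G/S=\tilde G$. Then $C(k)=k$. Because $L$ is injective over $S$, we have
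\begin{equation}\label{eq:contract}
h^j(Y\otimes Z^F)\cong H^j(\tilde G,C(Y)\otimes Z^\tau)
\end{equation}
for all $G$-modules $Z$. The proof of Lemma~\ref{lem:fixed} applies to $S$, and shows that the $T$-weights of $C(Y)$ are weights of $Y$. They also lie in the image of $\sigma^*$, which consists of the weights whose coordinates all have the same parity. As $n\ge3$, no short root has this property. So $C(\Lambda^2V)$ and $C(\nabla(\omega_2))$ have no nonzero weights, and $\tilde G$ acts trivially on them.

\smallskip
\emph{Step 3.} From \eqref{eq:spin} and \eqref{eq:contract} we now get
\begin{gather*}
h^2(\cG_0)=h^2(\cG_{\omega_2})=0,\qquad h^0(\Lambda^2V\otimes(S^2V)^F)=0,\\
\dim h^1((V\otimes S^2V)^F)=(V\otimes S^2V:\nabla(\omega_1))=1.
\end{gather*}
Tensor the exact sequence $0\to V^F\to S^2V\to\Lambda^2V\to0$ with $(S^2V)^F$. The middle term becomes $\cG_{2\omega_1}$, so $h^1(\cG_{2\omega_1})\ne0$.

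The dominant weights below $2\omega_1$ are $0$ and $\omega_2$. Thus $\cG$ has a submodule $\cG'$ with factors $\cG_0$, $\cG_{\omega_2}$, $\cG_{2\omega_1}$, in this order. The vanishing of $h^2$ shows that $h^1(\cG')$ maps onto $h^1(\cG_{2\omega_1})$. By Lemma~\ref{lem:LHS} we have $h^0(\cG/\cG')=0$, so $h^1(\cG')$ embeds in $h^1(\cG)=\Ext^1_{G^F}(L,L)$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{MT}}
If $G^F$ is not one of the listed groups, then \eqref{eq:sum} and Theorem~\ref{thm:nu} give $\Ext^1_{G^F}(L,L)=0$. The same two results and Proposition~\ref{prop:dim} give the final assertion of the theorem.

Conversely, $\SL_2(2)$, $\Sp_4(2)$ and the five groups in \eqref{MT.small} have quotients of order $p$, so their trivial modules have self-extensions. Proposition~\ref{prop:two} covers $\Sp_{2n}(2)$ for $n\ge3$. For odd $p$ the existence is known \cite{TZ1,Pil}, and we recall one reason. The two Weil characters of $\Sp_{2n}(p)$ of degree $(p^n+1)/2$ are distinct, and they have the same irreducible reduction modulo $p$ \cite{ZS}. By Lemma~\ref{lem:lift}\eqref{lift.rigid}, that reduction has a self-extension. \qed

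\subsection{Proof of Theorem~\ref{MT2}}
Suppose that an ordinary character reduces to $L$. By Theorem~\ref{MT} and Lemma~\ref{lem:lift}\eqref{lift.rigid}, it is the only such character and $L$ is liftable. It suffices to show that $\la$ is $0$ or $(q-1)\rho$. Write $\la_\alpha=\langle\la,\alpha^\vee\rangle$. Smith's theorem, Lemma~\ref{lem:levi}\eqref{levi.one} and Proposition~\ref{prop:sl2} show that for each $\alpha\in\Pi$,
\begin{equation}\label{eq:coeff}
\la_\alpha\in\{0,q-1\},\qquad\text{or}\qquad q=p\ \text{ and }\ \la_\alpha=p-2.
\end{equation}
This settles rank one, where $q\ne p$ by hypothesis. From now on the rank is at least two.

For adjacent simple roots $\alpha$ and $\delta$, put $m=-\langle\delta,\alpha^\vee\rangle$ and $m'=-\langle\alpha,\delta^\vee\rangle$, and consider the $G_\alpha$-summand
\[
L_{\alpha,\delta}=\bigoplus_jL_{\la-\delta-j\alpha}.
\]
Let $v$ be a highest weight vector of $L$. If $\la_\alpha=0$ and $p\nmid\la_\delta$, then $L_{\alpha,\delta}$ is generated by the nonzero vector $e_{-\delta}v$, which is a highest weight vector for $G_\alpha$. The contravariant form of $L$ is nondegenerate on $L_{\alpha,\delta}$, so this module is simple:
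\begin{equation}\label{eq:level}
L_{\alpha,\delta}\cong L(m)\qquad\text{if }\la_\alpha=0\text{ and }p\nmid\la_\delta.
\end{equation}
Below, $\chi(a)$ denotes the character of the Weyl module $\Delta(a)$ for $\SL_2$.

\subsubsection*{The case $q\ge4$}
By hypothesis $m,m'\le2$ when $q\le5$. So $L(m)$ is not liftable for $\SL_2(q)$, by Proposition~\ref{prop:sl2}. The nonzero values in \eqref{eq:coeff} are prime to $p$. By \eqref{eq:level}, therefore, either $\la=0$ or every $\la_\alpha$ is nonzero. It remains to exclude the possibility that $q=p\ge5$, $\la_\alpha=p-2$ and $\la_\delta\in\{p-2,p-1\}$, with $\alpha$ and $\delta$ adjacent.

In that situation put $\eta=s_\alpha\delta=\delta+m\alpha$. Then
\[
|\la+\rho|^2-|\la-\eta+\rho|^2=|\eta|^2\bigl(\langle\la+\rho,\eta^\vee\rangle-1\bigr)=|\eta|^2\bigl(\la_\delta+m'(p-1)\bigr).
\]
Since $m'+2<p$, this number is not in $p\,\ZZ[1/6]$. So $\la-\eta$ is not linked to $\la$, and $L(\la-\eta)$ is not a composition factor of $\Delta(\la)$. Nor is any $L(\la-j\alpha)$ with $j>0$, because $\Delta(p-2)$ is simple for $G_\alpha$.

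By Weyl's formula, the weight spaces of $\Delta(\la)$ over $\la-\delta+\ZZ\alpha$ have $G_\alpha$-character
\[
\chi(p-2)\chi(m)=\sum_{j=0}^m\chi(p-2+m-2j).
\]
Apart from $L$, only composition factors $L(\la-\delta-j\alpha)$ with $j\ne m$ can contribute to these weight spaces. By Smith's theorem, such a factor contributes exactly $L(p-2+m-2j)$. In the displayed sum, only the term $j=m$ is linked to $p-2-m$ for $G_\alpha$. Hence $L(p-2-m)$ is a direct summand of $L_{\alpha,\delta}$. As $1\le p-2-m\le p-3$, this contradicts Lemma~\ref{lem:levi}\eqref{levi.one} and Proposition~\ref{prop:sl2}.

\subsubsection*{Types $A_n$, $D_n$, $E_n$ with $n\ge5$}
By Smith's theorem and Lemma~\ref{lem:levi}\eqref{levi.two}, we have $\la_\alpha=\la_\delta\in\{0,q-1\}$ whenever $\alpha$ and $\delta$ are distinct and not adjacent. The complement of the Dynkin graph is connected, so $\la$ is $0$ or $(q-1)\rho$.

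\subsubsection*{Type $B_n$ with $n\ge5$ and $q=3$}
This is the only case left. The same argument shows that the first $n-1$ coefficients of $\la$ have a common value $a\in\{0,2\}$. Let $c$ be the last coefficient, and suppose that $c\ne a$. For $J=\{\alpha_1,\alpha_{n-1},\alpha_n\}$, Smith's theorem gives a summand $L(a)\boxtimes L'$ of $L$, where $L'$ is the simple module of type $B_2$ with highest weight $(a,c)$. By Lemma~\ref{lem:levi}\eqref{levi.two}, we reach a contradiction once we find a $G_{\alpha_{n-1}}$-summand $L(b)$ of $L'$ with $b\le2$ and $b\ne a$.

If $a=0$, then \eqref{eq:level} provides $b=1$. If $(a,c)$ is $(2,0)$ or $(2,1)$, then the Jantzen sum \cite[II.8.19]{Jan} vanishes, so $L'$ is the Weyl module, of dimension $14$ or $40$ respectively. Its weight spaces over $\la-(c+1)\alpha_n+\ZZ\alpha_{n-1}$ have character $\chi(1)$ in the first case and $2\chi(2)+\chi(0)$ in the second. In characteristic $3$ the weights $2$ and $0$ of $\SL_2$ are not linked, so we may take $b=1$ and $b=0$ respectively. \qed

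\end{document}
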